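\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Leb}{\mathcal L}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Convolution factors of fundamental domains]{Spectra and Fourier frames for the convolution factors of the Lebesgue measure on a fundamental domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gabardo and Lai asked for which fundamental domains $Q$ any two positive measures whose convolution is the Lebesgue measure on $Q$ are spectral, and they proved this for the unit cube. We prove it, with spectra that tile the dual lattice, for every fundamental domain on the line which is a finite union of intervals, and for all Cartesian products of such sets. We also classify the factors. For an arbitrary fundamental domain in any dimension, where orthogonal bases need not exist, we show that both factors have Fourier frames whose bounds have ratio arbitrarily close to one. These results rest on the fact that two independent random vectors are determined by their sum whenever the law of the sum is spectral. Finally, we answer the question of Gabardo and Lai on completing a prescribed spectrum to a tiling of the integers.
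\end{abstract}
\maketitle

\section{Introduction}

Write $e_\lambda(x)=e^{2\pi i\langle\lambda,x\rangle}$. A Borel probability measure $\mu$ on $\R^d$ is \emph{spectral}, with \emph{spectrum} $\Lambda$, if $\{e_\lambda\}_{\lambda\in\Lambda}$ is an orthonormal basis of $L^2(\mu)$. This system is a \emph{Fourier frame} with bounds $0<c\le C$ if
$$
c\|g\|^2\le\sum_{\lambda\in\Lambda}|\langle g,e_\lambda\rangle|^2\le C\|g\|^2\qquad(g\in L^2(\mu)).
$$
Fuglede \cite{Fu} conjectured that the normalized Lebesgue measure $\Leb_\Omega$ on a set $\Omega$ is spectral exactly when $\Omega$ tiles by translations. Jorgensen and Pedersen \cite{JP} found that singular measures can be spectral as well.

To bring singular measures into the tiling picture, Gabardo and Lai \cite{GL} replaced translation by convolution. Let $Q$ be a fundamental domain of a full-rank lattice, that is, a measurable set whose lattice translates partition $\R^d$ up to null sets. They considered the following statement.

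\medskip
\noindent{\bf $\mathcal F(Q)$:} \emph{If $\mu$ and $\nu$ are probability measures and $\mu*\nu=\Leb_Q$, then both are spectral.}
\medskip

Their main theorem says that $\mathcal F([0,1]^d)$ holds, and that the spectra can be chosen so that $\Lambda_\mu\oplus\Lambda_\nu=\Z^d$. Here $\oplus$ denotes a sum with unique representations. The proof starts from Lewis's classification \cite{Le} of the factors of $\Leb_{[0,1]}$. The absolutely continuous factors had been treated by Pedersen and Wang \cite{PW}, and the singular ones were shown to be spectral independently by An and He \cite{AH}. Gabardo and Lai asked for which other sets $\mathcal F(Q)$ holds. On the line, this statement is one direction of their generalized Fuglede conjecture. Recent criteria for the factors of a spectral measure to be spectral \cite{KLLL,Zho} make assumptions on one of the factors. Our first result makes none.

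\begin{theorem}\label{thmain}
Let $Q=Q_1\times\dots\times Q_d$, where each $Q_i\subset\R$ is a finite union of intervals and a fundamental domain of $\Z$. Then $\mathcal F(Q)$ holds. Moreover, whenever $\mu*\nu=\Leb_Q$, there are spectra $\Lambda_\mu$ of $\mu$ and $\Lambda_\nu$ of $\nu$ such that
$$
\Lambda_\mu\oplus\Lambda_\nu=\Z^d.
$$
\end{theorem}

The number of intervals is arbitrary and their endpoints may be irrational. The product structure cannot simply be dropped when $d\ge2$. There are non-spectral finite unions of cubes that tile periodically (see \cite{KM,FMM} for $d\ge3$ and the preprint \cite{Zha} for $d=2$), and each of them is a factor of a fundamental domain which is again a finite union of cubes. Our second result shows what survives with no hypothesis on $Q$. It applies to every fundamental domain, since the dual lattice is a spectrum of $\Leb_Q$.

\begin{theorem}\label{thframe}
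Let $\mu$ and $\nu$ be probability measures on $\R^d$ such that $\mu*\nu$ has a spectrum $\Lambda$.
\begin{enumerate}
\item[(i)] There is a Borel map $T$ with $T(x+y)=x$ for $\mu\otimes\nu$-almost every $(x,y)$.
\item[(ii)] The product $\mu\otimes\nu$ has the spectrum $\{(\lambda,\lambda):\lambda\in\Lambda\}$.
\item[(iii)] Each of $\mu$ and $\nu$ has a Fourier frame with frequencies in $\Lambda$. For every $\varepsilon>0$, each also has a Fourier frame with frequencies in $\R^d$ whose bounds satisfy $C/c<1+\varepsilon$.
\end{enumerate}
\end{theorem}

The closest results to (i) that we know are the uniformity theorems of Dutkay and Lai \cite{DL} and the no-overlap theorem of Deng and Chen \cite{DC} for spectral self-affine measures. Part (iii) is deduced from (ii) by the discretization theorem of Freeman and Speegle \cite{FS}, as sharpened by Bownik \cite{Bo}.

Our last result strengthens the tiling assertion for the unit interval. It settles the case left open in question (Q4) of \cite{GL}. For related work on tiling properties of spectra of self-similar measures, see \cite{AFJ}.

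\begin{theorem}\label{thQ4}
Let $\mu*\nu=\Leb_{[0,1]}$, where $\mu$ and $\nu$ have no atoms. For every spectrum $\Lambda_\mu$ of $\mu$ there is a spectrum $\Lambda_\nu$ of $\nu$ with $\Lambda_\mu\oplus\Lambda_\nu=\Z$.
\end{theorem}

Let us outline the proof of Theorem \ref{thmain} on the line. The difficult case is that of two singular continuous factors. Lewis's method uses the symmetry of the factors and the fact that their Fourier transforms vanish only at integers, and neither is available here. We use Theorem \ref{thframe}(i) instead. It implies that if the two supports are cut at gaps, any two of the resulting pieces still convolve to a finite union of intervals. Counting the endpoints of these intervals produces two pieces whose sum is a single interval. From this we deduce that $(\mu,\nu)$ is built from one of Lewis's pairs and a tiling of a finite cyclic group. The spectra are then assembled from these two parts.

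Theorem \ref{thframe} is proved in Section 2, and the factorizations are classified in Section 3. Section 4 constructs the spectra on the line and proves Theorem \ref{thQ4}. Products are treated in Section 5, and Section 6 lists what remains open.

\medskip
\noindent\emph{Note.} The fact about finite cyclic groups that we need (Proposition \ref{propCM}) is condition (T2) of Coven and Meyerowitz \cite{CM}. The published proofs known to us cover special cases, such as those in \cite{CM,LL1}, so we include a complete proof. We recall the idea of a descent through independently translated residue classes with a common complement from an informal announcement, for which we cannot give a reference. We use the proposition as a tool and claim no priority for it.

\section{Factorization of spectral measures}

We write $\widehat\mu(\xi)=\int e_{-\xi}\,d\mu$. The restriction of $\mu$ to $E$, not normalized, is $\mu_E$, and the reflection of $\mu$ in the origin is $\check\mu$. For a finite set $A$ we put $\delta_A=\sum_{a\in A}\delta_a$. Absolutely continuous measures are identified with their densities.

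We shall use the following theorem of Bownik \cite[Section 7]{Bo}. Let $(\psi_t)$ be a bounded measurable family in a separable Hilbert space such that $\int|\langle g,\psi_t\rangle|^2\,dm(t)=\|g\|^2$ for all $g$, where $m$ is a $\sigma$-finite measure. Then for every $\varepsilon>0$ there is a sequence $(t_n)$, possibly with repetitions, such that $(\psi_{t_n})$ is a frame whose bounds have ratio less than $1+\varepsilon$.

\begin{proof}[Proof of Theorem \ref{thframe}]
(i) A translate of a spectrum is a spectrum, so in this part we may assume that $0\in\Lambda$. Then $\widehat\mu(\lambda)\widehat\nu(\lambda)=0$ for $\lambda\in\Lambda\setminus\{0\}$. Let $X,Y$ be independent with laws $\mu,\nu$, let $Z=X+Y$, and let $\Pi$ be the conditional expectation given $Z$. The functions $e_\lambda(Z)=e_\lambda(X)e_\lambda(Y)$ form an orthonormal basis of the range of $\Pi$. For a bounded real Borel function $\phi$, Parseval's identity gives
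\begin{equation}\label{eqind}
\langle\Pi\phi(X),\Pi\phi(Y)\rangle
=\sum_{\lambda\in\Lambda}\widehat{\phi\mu}(\lambda)\,\widehat\nu(\lambda)\,
\overline{\widehat\mu(\lambda)\,\widehat{\phi\nu}(\lambda)}
=\E\phi(X)\,\E\phi(Y),
\end{equation}
because only the term $\lambda=0$ survives.

Let $(X',Y')$ be a copy of $(X,Y)$ which is conditionally independent of it given $Z$. In particular $X'+Y'=Z$. By \eqref{eqind}, the products $\phi(X)\phi(Y')$ and $\phi(X')\phi(Y)$ have mean $\E\phi(X)\,\E\phi(Y)$. By independence, so do $\phi(X)\phi(Y)$ and $\phi(X')\phi(Y')$. Hence
$$
\E\big[(\phi(X)-\phi(X'))(\phi(Y')-\phi(Y))\big]=0.
$$
Take $\phi(x)=\arctan x_j$. Since $X-X'=Y'-Y$, the integrand is non-negative, and it is positive unless $X_j=X_j'$. Thus $X=X'$ almost surely. This means that the conditional law of $X$ given $Z$ is a Dirac mass, which is (i).

(ii) By (i), $\Pi$ is the identity on $L^2(\mu\otimes\nu)$. So the functions $e_\lambda(x)e_\lambda(y)$, $\lambda\in\Lambda$, form an orthonormal basis of this space.

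(iii) Expanding the function $(x,y)\mapsto g(x)$ in this basis, we obtain
$$
\sum_{\lambda\in\Lambda}|\widehat\nu(\lambda)|^2\,|\langle g,e_\lambda\rangle_{L^2(\mu)}|^2=\|g\|^2_{L^2(\mu)}.
$$
Bownik's theorem gives $\lambda_n\in\Lambda$ such that $(e_{\lambda_n})$ is a frame for $L^2(\mu)$ with $C/c<1+\varepsilon$. No frequency occurs more than $C$ times, so deleting the repetitions leaves a Fourier frame. This proves the first assertion.

For the second, note that the operator $g\mapsto\langle g,e_\lambda\rangle e_\lambda$ is norm continuous in $\lambda$. Given $\eta>0$, we can therefore make the frequencies distinct while changing the $n$th operator by at most $2^{-n}\eta$. The frame bounds change by at most $\eta$, and their ratio stays below $1+\varepsilon$ if $\eta$ is small. The same argument applies to $\nu$.
\end{proof}

\section{Factorization of the Lebesgue measure on a union of intervals}

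In this section $Q\subset\R$ is a fundamental domain of $\Z$, so that $\Leb_Q=\chi_Q$, and $\mu,\nu$ are probability measures with $\mu*\nu=\chi_Q$. For finite $A,B\subset\Z$ we write $A\oplus B=\Z_N$ if the sums $a+b$ represent each residue modulo $N$ exactly once.

We first recall the part of Lewis's theorem that we need (\cite{Le}, see also \cite[Section 2]{GL}). If $\sigma,\tau$ are probability measures on $[0,1]$ without atoms and $\sigma*\tau=\Leb_{[0,1]}$, then there are integers $N_k\ge2$ such that, possibly after interchanging $\sigma$ and $\tau$,
\begin{equation}\label{eqLewis}
\sigma=\eta_1*\eta_3*\cdots,\qquad \tau=\eta_2*\eta_4*\cdots,\qquad
\eta_k=\frac1{N_k}\sum_{j=0}^{N_k-1}\delta_{j/M_k},
\end{equation}
where $M_k=N_1\cdots N_k$ and $M_0=1$. In particular, both supports are nowhere dense. Our aim is the following extension.

\begin{theorem}\label{thclass}
Suppose that $Q$ is a finite union of intervals. After translating the measures and possibly interchanging them, there are an integer $N\geq1$ and a finite set $B\subset\Z$ for which one of the following holds.

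\smallskip
\noindent{\bf Type I.} $\mu=\Leb_\Omega$ for some measurable set $\Omega$, and $\nu=|B|^{-1}\delta_{B/N}$.

\smallskip
\noindent{\bf Type II.} $\mu=|A|^{-1}\delta_{A/N}*\sigma$ and $\nu=|B|^{-1}\delta_{B/N}*\tau$, where $A\oplus B=\Z_N$ and $\sigma,\tau$ are probability measures without atoms such that $\sigma*\tau=\Leb_{[0,1/N]}$.
\end{theorem}

By Theorem \ref{thframe}(i), for all Borel sets $E$ and $F$,
\begin{equation}\label{eqrect}
\mu_E*\nu_F=\chi_{Q(E,F)},\qquad Q(E,F)=\{z\in Q:\ T(z)\in E,\ z-T(z)\in F\}.
\end{equation}
This is enough to detect Type I, for any measurable $Q$. The rationality assertion in the next lemma goes back to Lagarias and Wang \cite{LW}. We prove it with Tijdeman's dilation argument \cite{Ti}, as in \cite{GGRT}.

\begin{Lem}\label{lematom}
Let $Q$ be any fundamental domain of $\Z$. If $\mu$ and $\nu$ are not both singular continuous, then the pair is of Type I.
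\end{Lem}

\begin{proof}
If one measure has an atom, the other is absolutely continuous. So we may assume that some non-zero restriction $\mu_E$ has a density bounded by a constant $C$. If $\nu(F)>0$, then $\mu_E*\nu_F$ is a non-zero indicator function bounded by $C\nu(F)$, whence $\nu(F)\ge1/C$. Thus $\nu$ has finite support $D$. By \eqref{eqrect}, $\nu(\{b\})\mu$ is an indicator function for each $b\in D$. Therefore $\mu=\Leb_\Omega$ and $\nu=|D|^{-1}\delta_D$, where $\Omega$ has measure $1/|D|$.

Translate so that $0\in D$. It remains to show that $D\subset\mathbb Q$. The periodization $\phi$ of $\chi_\Omega$ is integer-valued and satisfies $\phi*\delta_D=1$ on $\R/\Z$. For a prime $p>|D|$, with $pD$ counted with multiplicity,
$$
\phi*\delta_{pD}\equiv\phi*\delta_D^{*p}=|D|^{p-1}\equiv1\pmod p.
$$
The left side is non-negative and has mean $1$, so it equals $1$. By iteration, $\phi*\delta_{rD}=1$ for all positive $r$ coprime to $|D|!$.

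Let $D_0=D\cap\mathbb Q$, and let $L$ be a positive multiple of $|D|!$ with $LD_0\subset\Z$. If $n\neq0$ and $\widehat\phi(n)\ne0$, then $\widehat{\delta_D}((1+Lm)n)=0$ for all $m\ge0$. Averaging over $m$ gives $\widehat{\delta_{D_0}}(n)=0$. So the integer-valued function $\phi*\delta_{D_0}$ equals the constant $|D_0|/|D|$, and $D_0=D$.
\end{proof}

For the rest of the section, $Q$ is a finite union of non-degenerate closed intervals and $\mu,\nu$ have no atoms. The supports $K=\supp\mu$ and $K'=\supp\nu$ are compact and have no isolated points, and $K+K'=Q$. We translate so that $\min K=\min K'=0$, and fix $\varepsilon>0$ with $[0,\varepsilon]\subset Q$. A \emph{piece} of $K$ is a relatively open and closed subset. A \emph{gap} of $K$ is a bounded component of its complement.

\begin{Lem}\label{lempiece}
If $E$ and $F$ are pieces of $K$ and $K'$, then $E+F$ and $E-F$ are finite unions of non-degenerate closed intervals, and
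$$
\mu_E*\nu_F=\chi_{E+F},\qquad \mu_E*(\nu_F)^{\vee}=\chi_{E-F}.
$$
\end{Lem}

\begin{proof}
Recall that a bounded set $G$ is a finite union of intervals, up to a null set, if and only if $\|\chi_G(\cdot+h)-\chi_G\|_2^2=O(|h|)$. This condition depends only on $|\widehat{\chi_G}|$.

The Fourier transform of $\mu*\check\nu$ vanishes on $\Z\setminus\{0\}$, so its periodization is $1$. Hence $\mu*\check\nu\le1$. Now $f=\mu_E*(\nu_F)^\vee$ satisfies $0\le f\le1$ and $|\widehat f|=|\widehat{\chi_{Q(E,F)}}|$. Thus $\int f^2=\int f$, and $f$ is an indicator function. It is the indicator of a finite union of intervals as soon as $Q(E,F)$ is such a union. In particular, $\mu*\check\nu$ has bounded variation.

Put $u=(x\mu)*\nu=T\chi_Q$ and $v=\mu*(y\nu)=(z-T)\chi_Q$. Then
$$
u*\check v=\big((x\mu)*(y\nu)^\vee\big)*(\check\mu*\nu).
$$
The first factor is bounded by a multiple of $\mu*\check\nu$, and the second has bounded variation. So $u*\check v$ is Lipschitz. Since $u$ is bounded and $u+v=z\chi_Q$ has bounded variation, $u*\check u$ is Lipschitz too. Therefore
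$$
\|u(\cdot+h)-u\|_2^2=O(|h|),
$$
and the same holds for $v$. The piece $E$ is at positive distance from $K\setminus E$, and $F$ is at positive distance from $K'\setminus F$. By Chebyshev's inequality, the set of $z$ for which exactly one of $z$ and $z+h$ lies in $Q(E,F)$ has measure $O(|h|)$. So $Q(E,F)$ is a finite union of intervals up to a null set. Finally, the two convolutions have supports $E+F$ and $E-F$.
\end{proof}

It follows that if $E\times F$ and $E'\times F'$ are disjoint products of pieces, then $E+F$ does not meet the interior of $E'+F'$. We use this repeatedly.

\begin{Lem}\label{lemcantor}
The sets $K$ and $K'$ are nowhere dense.
\end{Lem}

\begin{proof}
Suppose that $K$ contains an interval $I$ of positive length. For each gap $(t,t')$ of $K'$, the intervals $I+t$ and $I+t'$ have disjoint interiors, so the gap is at least as long as $I$. Hence $K'$ is a finite union of non-degenerate intervals. By the same argument, so is $K$. For components $E$ of $K$ and $F$ of $K'$, the convolution $\mu_E*\nu_F$ is then the indicator of an interval. This contradicts \eqref{eqLewis}.
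\end{proof}

Suppose that $x<x'$ lie in $K$, that $y'<y$ lie in $K'$, and that $x+y=x'+y'$. We call $[x,x']\times[y',y]$ a \emph{square}, and the common sum its \emph{level}. The next lemma is the main step.

\begin{Lem}\label{lemsquare}
Two squares of different levels have no common interior point $(s,t)$ with $s+t<\varepsilon$.
\end{Lem}

\begin{proof}
By Lemma \ref{lemcantor} it suffices to consider points with $s\notin K$ and $t\notin K'$. Let $E_-,E_+$ be the parts of $K$ to the left and right of $s$, and let $F_-,F_+$ be the parts of $K'$ to the left and right of $t$. Put $Q_{\alpha\beta}=E_\alpha+F_\beta$. The level of a square containing $(s,t)$ belongs to $Q_{-+}\cap Q_{+-}$. We show that this intersection has at most one point.

For finite unions of intervals $I$ and $J$, let
$$
[I,J]=\sum_z\chi_I'(\{z\})\,\chi_J'(\{z\}),
$$
where the derivatives are taken as measures. This is the mass at $0$ of $-(\chi_I*\check\chi_J)''$. It is symmetric, and additive in each indicator function. If $I\subset J$, it counts the common endpoints. If $I$ and $J$ have disjoint interiors, it equals $-\#(I\cap J)$.

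Regrouping the four factors of $\mu_{E_-}*\nu*\check\mu*(\nu_{F_-})^\vee$ gives
$$
\chi_{E_-+K'}*\check\chi_{K+F_-}=\chi_{E_--F_-}*\check\chi_{K-K'}.
$$
Since $E_--F_-\subset K-K'$, we obtain
\begin{align*}
0\le[E_-+K',\,K+F_-]&=[Q_{--}\cup Q_{-+},\,Q_{--}\cup Q_{+-}]\\
&=[Q_{--},Q]-[Q_{--},Q_{++}]+[Q_{-+},Q_{+-}].
\end{align*}
Now $Q_{--}\subset[0,s+t)$ and $Q_{++}\subset(s+t,\infty)$, and $0$ is the only endpoint of $Q$ in $[0,\varepsilon)$. So the right side equals $1-\#(Q_{-+}\cap Q_{+-})$.
\end{proof}

\begin{Lem}\label{lemgap}
Let $(s,s')$ be a gap of $K$ with $s'<\varepsilon/2$, and let $t=s'-s$. Then $t\in K'$ and $K'\cap(t,2t)=\emptyset$. The same holds with $K$ and $K'$ interchanged.
\end{Lem}

\begin{proof}
Let $E_-=K\cap[0,s]$ and $E_+=K\setminus E_-$. The closed set $E_-+K'$ contains $[0,s')$, so $s'=x+y$ with $x\in E_-$ and $y\in K'$. This gives a square $[x,s']\times[0,y]$ of level $s'$. If $x<s$, then $K$ has a gap inside $(x,s)$. The square attached to that gap in the same way has a smaller level and overlaps the first one near the horizontal axis, contrary to Lemma \ref{lemsquare}. Hence $x=s$ and $t=y\in K'$, and $[s,s']\times[0,t]$ is a square.

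Let $[s',z]$ be the leftmost component of $E_++K'$, so that $z>s'$. Suppose that $z<s'+t$. Since $z<\varepsilon$, the points just to the right of $z$ belong to $E_-+K'$, and hence so does $z$. Write
$$
z=x_1+y_1=x_2+y_2,\qquad x_1\in E_-,\quad x_2\in E_+,\quad y_1,y_2\in K'.
$$
Then $y_2<t<y_1$. The square $[x_1,x_2]\times[y_2,y_1]$ has level $z$ and overlaps $[s,s']\times[0,t]$ in $(s,s')\times(y_2,t)$, which is again impossible. Therefore $E_++K'$ contains $[s',s'+t]$. Consequently $s+K'$ misses $(s',s'+t)$, as required.
\end{proof}

\begin{Lem}\label{leminterval}
There are pieces $E$ of $K$ and $F$ of $K'$ with $E+F=[0,\ell]$ for some $\ell>0$.
\end{Lem}

\begin{proof}
Take a gap $(s,s')$ of $K$ with $s'<\varepsilon/2$, and let $t=s'-s$. Let $t'$ be the next point of $K'$ after $t$, with $t'=\infty$ if there is none. By Lemma \ref{lemgap}, $t'\ge2t$. If $t'\ge s'$, take $E=K\cap[0,s]$ and $F=K'\cap[0,t]$. Every representation of a point of $[0,s')$ uses only these pieces, so $E+F=[0,s']$.

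If $t'<s'$, apply Lemma \ref{lemgap} to the gap $(t,t')$ of $K'$, whose length is $s_1=t'-t\ge t$. The next point of $K$ after $s_1$ is at least $2s_1\ge t'$. As before, the pieces $K\cap[0,s_1]$ and $K'\cap[0,t]$ have sum $[0,t']$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thclass}]
By Lemma \ref{lematom} we may assume that there are no atoms. Take $E,F$ from Lemma \ref{leminterval} and put $\sigma_0=\mu_E$, $\tau_0=\nu_F$, so that $\sigma_0*\tau_0=\chi_{[0,\ell]}$. Up to scaling and interchange, these measures are given by \eqref{eqLewis}. Let $\ell_k=\ell/M_k$, and let $\sigma_k,\tau_k$ be the restrictions of $\sigma_0,\tau_0$ to $[0,\ell_k)$. Then
$$
\sigma_k*\tau_k=\chi_{[0,\ell_k]},\qquad \Sigma_k:=\supp\sigma_k\subset[0,\ell_k),
$$
and $\sigma_0$ is a finite sum of translates of $\sigma_k$ by elements of $\ell_k\Z$. Let $H=\bigcup_k\ell_k\Z$.

We claim that for $h\notin H$ the closed set $h+\ell_k\Z+\Sigma_k$ meets $\Sigma_k$ in a nowhere dense subset of $\Sigma_k$. Otherwise it contains $c+\Sigma_j$ for some $c\in H$ and some even $j>k$. The $j$th factor in \eqref{eqLewis} belongs to $\tau_0$, so $\ell_k\Z+\Sigma_k\subset\ell_{j-1}\Z+\Sigma_j$. Adding $\supp\tau_j$, we get
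$$
c+[0,\ell_j]\subset h+\ell_{j-1}\Z+[0,\ell_j].
$$
As $\ell_{j-1}\ge2\ell_j$, this forces $c-h\in\ell_{j-1}\Z$, a contradiction.

By Lemma \ref{lempiece}, $\mu*\tau_0=\chi_G$ for a finite union of intervals $G$. Convolving with $\sigma_0$ and differentiating gives $\mu*(\delta_0-\delta_\ell)=\chi_G'*\sigma_0$, that is,
$$
\mu=\chi_G'*\sum_{n\ge0}\delta_{n\ell}*\sigma_0.
$$
Take $k$ so large that endpoints of $G$ which are congruent modulo $H$ are congruent modulo $\ell_k$. Then
$$
\mu=\sum_p a(p)\,\delta_p*\sigma_k,
$$
where the $a(p)$ are integers and $p$ runs over finitely many cosets of $\ell_k\Z$ that are distinct modulo $H$. Within one coset the sets $p+\Sigma_k$ are disjoint. By the claim, for each $p$ there is therefore an open interval which meets $p+\Sigma_k$ and none of the other translates. On this interval $\mu=a(p)\,\delta_p*\sigma_k$. Since $\mu$ is positive and compactly supported, all $a(p)$ are non-negative and only finitely many are non-zero.

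The same argument, with $j$ odd, applies to $\nu$. Thus for large $k$ we have $\mu=a*\sigma_k$ and $\nu=b*\tau_k$, where $a$ and $b$ are finite sums of Dirac masses, both including $\delta_0$. Since $a*b*\chi_{[0,\ell_k]}=\chi_Q$, the corresponding translates of $[0,\ell_k]$ tile $\R/\Z$. Hence $\ell_k=1/N$ for an integer $N$, and $a=\delta_{A/N}$, $b=\delta_{B/N}$ with $A\oplus B=\Z_N$. Normalizing $\sigma_k$ and $\tau_k$ gives Type II.
\end{proof}

For these sets, the theorem also answers question (Q2) of \cite{GL}.

\begin{Cor}
Let $Q$ be a fundamental domain of $\Z$ which is a finite union of intervals. Then $\Leb_Q$ is the convolution of two singular continuous probability measures if and only if all differences between endpoints of components of $Q$ are rational.
\end{Cor}

\begin{proof}
Necessity follows from Theorem \ref{thclass}. Conversely, if the differences are rational, then $\chi_Q=\delta_C*\chi_{[0,1/N]}$ for some $N$ and some finite set $C$. Now factor the interval by \eqref{eqLewis}.
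\end{proof}

\section{The spectral property}

We begin with the finite part of the factorization. Let $G$ be a cyclic group of order $N$, and for $A\subset G$ put $\widehat A(\gamma)=\sum_{a\in A}\gamma(a)$. Characters of the same order are Galois conjugate. We may therefore say that $A$ \emph{vanishes at $n$} if $\widehat A(\gamma)=0$ for one, and hence for every, character $\gamma$ of order $n$. Let $S_A$ be the set of prime powers $s>1$ dividing $N$ at which $A$ vanishes, and let $p(s)$ be the prime dividing $s$.

Suppose that $A\oplus B=G$. At each divisor $n>1$ of $N$, one of $A$ and $B$ vanishes. Evaluating cyclotomic polynomials at $1$ shows that $\prod_{s\in S_A}p(s)$ divides $|A|$, and similarly for $B$. Since $|A||B|=N$, it follows, as in \cite{CM}, that
\begin{equation}\label{eqT1}
S_A\text{ and }S_B\text{ partition the prime powers dividing }N,\qquad |A|=\prod_{s\in S_A}p(s).
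\end{equation}
By a \emph{product from} a set $S$ of prime powers we mean a product of one or more elements of $S$ belonging to distinct primes. The alternative between rows and columns in the next proof is akin to the splitting of \L aba and Londner \cite{LL2}. See also the Note in the introduction.

\begin{Prop}\label{propCM}
If $A\oplus B=G$, then $A$ vanishes at every product from $S_A$, and $B$ vanishes at every product from $S_B$.
\end{Prop}

\begin{proof}
We use induction on $N$, the case $N=1$ being empty. Fix a prime $p\mid N$ and write $G=P\times M$, where $P$ is a $p$-group with generator $g$ and $p\nmid|M|$. Let $H=pP\times M$, and put $A_i=(A-ig)\cap H$ and $B_i=(B-ig)\cap H$ for $0\le i<p$. A character $\psi$ of $H$, of order $n$, has $p$ extensions $\gamma$ to $G$, and
$$
\widehat A(\gamma)=\sum_{i=0}^{p-1}\gamma(g)^i\,\widehat{A_i}(\psi).
$$
This gives two facts, which hold for $B$ as well.
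\begin{enumerate}
\item[(a)] If $p\mid n$, all extensions have order $pn$. The set $A$ vanishes at $pn$ if and only if all $\widehat{A_i}(\psi)$ are zero.
\item[(b)] If $p\nmid n$, one extension has order $n$ and the others have order $pn$. The set $A$ vanishes at $n$ if and only if $\sum_i\widehat{A_i}(\psi)=0$, and at $pn$ if and only if all $\widehat{A_i}(\psi)$ are equal.
\end{enumerate}

Let $c_{ij}=\chi_{A_i}*\chi_{B_j}$ on $H$. One of $A$ and $B$ vanishes at $pn$. So (a) shows that $c_{ij}$ is invariant under $pP$, and we may regard it as a function on $M$. Together, (a) and (b) show that $c_{ij}-c_{i'j}-c_{ij'}+c_{i'j'}=0$. By the invariance, the tiling equation reads
$$
\sum_{i+j\equiv k\ (\mathrm{mod}\ p)}c_{ij}=1\qquad(0\le k<p).
$$
At each point of $M$, the matrix $(c_{ij})$ thus has entries $0$ and $1$, has exactly $p$ ones, and is of the form $\alpha_i+\beta_j$. If neither $\alpha$ nor $\beta$ were constant, it would have three different entries. So its ones fill either one row or one column.

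Let $F$ be the indicator of the set of points of $M$ where they fill a row. Put $u=\sum_jc_{0j}$ and $v=\sum_ic_{i0}$. Then $u\equiv1-F$ and $v\equiv F$ modulo $p$. Regrouping the factors gives $u*v=c_{00}*\sum_{i,j}c_{ij}$ on $H$, which is constant. Hence the convolution of $u$ and $v$ on $M$ is also constant. In $\mathbb F_p[M]$, therefore, $F*F$ is a constant function, and so is $F^{*p}$. But $F^{*p}(px)\equiv F(x)$, because multiplication by $p$ permutes $M$. Thus $F$ is constant. After interchanging $A$ and $B$ if necessary, $F=0$, and so $\sum_jc_{ij}=1$ for every $i$.

For any $t_0,\dots,t_{p-1}\in pP$, the sets $B_j+t_j$ are consequently disjoint, and their union $B^t$ satisfies $A_i\oplus B^t=H$ for every $i$. By \eqref{eqT1}, the sets $S'=S_{A_i}$ and $S''=S_{B^t}$ do not depend on $i$ or $t$. The induction hypothesis applies to all these tilings. Let $\psi$ be a character of $H$ of order $n$.

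If $n$ is a product from $S'$, then all $\widehat{A_i}(\psi)$ are zero. So $A$ vanishes at $pn$, and also at $n$ if $p\nmid n$. In addition $A$ vanishes at $p$, since the $A_i$ have equal size.

If $n$ is a product from $S''$, then $\sum_j\psi(t_j)\widehat{B_j}(\psi)=0$ for all $t$. If $p\nmid n$, this says that $B$ vanishes at $n$. If $p\mid n$, varying one $t_j$ at a time shows that all $\widehat{B_j}(\psi)$ are zero, so $B$ vanishes at $pn$.

For a prime power $s$, put $s^*=ps$ if $p\mid s$, and $s^*=s$ otherwise. We have shown that $A$ vanishes at all products from $\{p\}\cup\{s^*:s\in S'\}$, and $B$ at all products from $\{s^*:s\in S''\}$. These two sets partition the prime powers dividing $N$. By \eqref{eqT1}, they are $S_A$ and $S_B$.
\end{proof}

Following \L aba \cite{La}, for $A\oplus B=\Z_N$ we define
$$
L_A=\Big\{\sum_{s\in S_A}k_s\frac Ns:\ k_s\in\Z,\ 0\le k_s<p(s)\Big\},
$$
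and similarly $L_B$. The difference of the elements given by two different choices of the $k_s$ has, in $\Z_N$, an order which is a product from $S_A$. By Proposition \ref{propCM} and \eqref{eqT1}, $L_A$ is a spectrum of $|A|^{-1}\delta_{A/N}$. Also $L_A\oplus L_B=\Z_N$, and $L_A$ is determined by $B$ and $N$.

We need one more observation. Suppose that $\alpha$ is a finitely supported measure on $N^{-1}\Z$ with spectrum $L$, and that $\sigma$ is compactly supported with spectrum $\Gamma\subset N\Z$. Then
\begin{equation}\label{eqsum}
L\oplus\Gamma\ \text{ is a spectrum of }\ \alpha*\sigma.
\end{equation}
Indeed, $\widehat\alpha$ has period $N$, so
$$
\sum_{l\in L}\sum_{\gamma\in\Gamma}|\widehat{\alpha*\sigma}(\xi+l+\gamma)|^2
=\sum_{l\in L}|\widehat\alpha(\xi+l)|^2\sum_{\gamma\in\Gamma}|\widehat\sigma(\xi+l+\gamma)|^2=1
$$
for all $\xi$, and this identity characterizes spectra \cite{JP}.

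\begin{proof}[Proof of Theorem \ref{thmain} on $\R$]
We consider the two types in Theorem \ref{thclass}.

For Type II, the main theorem of \cite{GL}, rescaled, gives spectra $\Gamma_\sigma,\Gamma_\tau\subset N\Z$ of $\sigma,\tau$ with $\Gamma_\sigma\oplus\Gamma_\tau=N\Z$. By \eqref{eqsum},
$$
\Lambda_\mu=L_A\oplus\Gamma_\sigma,\qquad\Lambda_\nu=L_B\oplus\Gamma_\tau
$$
are spectra of $\mu$ and $\nu$. Their sum is $L_A\oplus L_B\oplus N\Z=\Z$.

For Type I, put $A(x)=\{a\in\Z:x+a/N\in\Omega\}$. Since $\Omega$ tiles with $B/N+\Z$, we have $A(x)\oplus B=\Z_N$ for almost every $x$. The set $L=L_{A(x)}$ does not depend on $x$, and $\Omega$ has measure $|L|/N$. For $g\in L^2(\Omega)$, Parseval's identity on $[0,1/N]$ and then on $A(x)$ gives
\begin{align*}
\sum_{\lambda\in L+N\Z}\Big|\int_\Omega g\,e_{-\lambda}\Big|^2
&=\frac1N\int_0^{1/N}\sum_{l\in L}\Big|\sum_{a\in A(x)}g(x+a/N)\,e_{-l}(a/N)\Big|^2dx\\
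&=\frac{|L|}N\int_\Omega|g|^2.
\end{align*}
So the unit vectors $e_\lambda$, $\lambda\in L+N\Z$, satisfy Parseval's identity in $L^2(\mu)$, and hence form an orthonormal basis. Take $\Lambda_\mu=L\oplus N\Z$ and $\Lambda_\nu=L_B$.
\end{proof}

\begin{Cor}
If a finite union of intervals $\Omega$ tiles $\R$ by translations and $\mu*\nu=\Leb_\Omega$ for probability measures $\mu,\nu$, then both measures are spectral.
\end{Cor}

\begin{proof}
Every tiling by $\Omega$ is periodic \cite{LW}. So there is a finite set $C$ with $\Leb_\Omega*|C|^{-1}\delta_C=\Leb_Q$, where $Q=\Omega+C$ is a fundamental domain of a lattice. Rescale and apply Theorem \ref{thmain}.
\end{proof}

We now turn to prescribed spectra.

\begin{proof}[Proof of Theorem \ref{thQ4}]
After translation, the two measures are those of \eqref{eqLewis} in some order. Say that $k$ \emph{belongs to} the measure containing the factor $\eta_k$. The zero set of $\widehat{\eta_k}$ is $M_{k-1}\Z\setminus M_k\Z$. Thus for distinct integers $m,n$, the functions $e_m,e_n$ are orthogonal for exactly one of the two measures. It is the one to which the least $k$ with $m\not\equiv n\pmod{M_k}$ belongs.

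We may assume that $0\in\Lambda_\mu$, so that $\Lambda_\mu\subset\Z$. Call $W\subset\Z$ \emph{$\nu$-orthogonal} if its exponentials are orthogonal in $L^2(\nu)$. For such $W$, the sum $\Lambda_\mu+W$ is direct.

If $k$ belongs to $\mu$ and a class modulo $M_{k-1}$ meets $\Lambda_\mu$, then all its subclasses modulo $M_k$ meet $\Lambda_\mu$. Otherwise an integer in a missing subclass would be orthogonal to all of $\Lambda_\mu$. We now show that a finite $\nu$-orthogonal set $W\ni0$ can be enlarged in two ways.

\smallskip
(a) \emph{$W$ is contained in a spectrum of $\nu$.} Choose $k\geq2$ so that the points of $W$ are distinct modulo $M_k$. Enlarge $W$ to a maximal $\nu$-orthogonal set $L$ with this property. The preceding argument shows that $|L|$ is the product of the $N_j$ with $j\le k$ belonging to $\nu$. So $L$ is a spectrum of the convolution of the corresponding $\eta_j$. By \cite{GL}, the convolution of the remaining factors of $\nu$ has a spectrum in $M_k\Z$ containing $0$. Now apply \eqref{eqsum}.

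\smallskip
(b) \emph{If $n\in\Z\setminus(\Lambda_\mu+W)$, then $W\cup\{n-\lambda\}$ is $\nu$-orthogonal for some $\lambda\in\Lambda_\mu$.} The set $V=n-W$ is $\nu$-orthogonal and disjoint from $\Lambda_\mu$. We define classes $\Z=C_0\supset C_1\supset\cdots$ modulo $M_0,M_1,\dots$, all meeting $\Lambda_\mu$, and stop when one of them misses $V$. If $k$ belongs to $\nu$, let $C_k$ be the subclass containing $\Lambda_\mu\cap C_{k-1}$. If $k$ belongs to $\mu$, let $C_k$ be the subclass containing $V\cap C_{k-1}$.

Points of $\Lambda_\mu$ drop out only at indices belonging to $\mu$, and points of $V$ only at indices belonging to $\nu$. A point of $V$ lying in every $C_k$ would be orthogonal to all of $\Lambda_\mu$ in $L^2(\mu)$, which is impossible. So some $C_k$ misses $V$. For $\lambda\in\Lambda_\mu\cap C_k$ the set $V\cup\{\lambda\}$ is $\nu$-orthogonal, which proves (b).

\smallskip
Let $(n_i)$ enumerate $\Z$, and let $(\xi_i)$ take every rational value infinitely often. Using (a) and (b) alternately, we construct increasing finite $\nu$-orthogonal sets $W_i$ with
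$$
n_i\in\Lambda_\mu+W_i,\qquad\sum_{w\in W_i}|\langle e_{\xi_i},e_w\rangle_{L^2(\nu)}|^2>1-\frac1i.
$$
Their union $\Lambda_\nu$ satisfies $\Lambda_\mu\oplus\Lambda_\nu=\Z$. The closed span of its exponentials contains $e_\xi$ for every rational $\xi$, so it is all of $L^2(\nu)$.
\end{proof}

\section{The higher dimensional case}

For the cube, the following theorem is proved in \cite[Section 5]{GL} from the explicit form of the factors. A short argument with entire functions covers all products.

\begin{theorem}\label{thprod}
Let $Q_1,\dots,Q_d\subset\R$ be bounded sets of positive measure, and let $\mu,\nu$ be probability measures with $\mu*\nu=\Leb_{Q_1\times\dots\times Q_d}$. Then
$$
\mu=\mu_1\otimes\dots\otimes\mu_d,\qquad\nu=\nu_1\otimes\dots\otimes\nu_d,\qquad\mu_j*\nu_j=\Leb_{Q_j},
$$
where $\mu_j$ and $\nu_j$ are the marginals.
\end{theorem}

\begin{proof}
The last identity follows by projection. All the measures have compact support, so their Fourier transforms are entire functions of exponential type. Since $\widehat\mu(\zeta)$ divides $\prod_j\widehat{\Leb_{Q_j}}(\zeta_j)$, its zero divisor is a sum of hyperplanes $\{\zeta_j=c\}$ with $c\ne0$. Restricting to the $j$th axis shows that the multiplicity of this hyperplane is the multiplicity of $c$ as a zero of $\widehat{\mu_j}$. Hence
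$$
\widehat\mu(\zeta)=e^{h(\zeta)}\prod_j\widehat{\mu_j}(\zeta_j),
$$
where $h$ is entire and vanishes on the coordinate axes. By Hadamard's factorization theorem, $h$ is linear on each complex line through $0$. So $h$ is linear, and therefore zero. The same argument applies to $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmain} on $\R^d$]
The one-dimensional case gives spectra of the marginals with $\Lambda_{\mu_j}\oplus\Lambda_{\nu_j}=\Z$. By Theorem \ref{thprod}, the Cartesian products $\prod_j\Lambda_{\mu_j}$ and $\prod_j\Lambda_{\nu_j}$ are spectra of $\mu$ and $\nu$. Their sum is direct and equals $\Z^d$.
\end{proof}

\section{Remarks and open questions}

We have not decided $\mathcal F(Q)$ for every measurable fundamental domain on the line. Lemma \ref{lematom} and the proof for Type I use no regularity of $Q$. So the conclusion of Theorem \ref{thmain} can fail on the line only if both factors are singular continuous and $Q$ is not a finite union of intervals. In that case Theorem \ref{thframe} still applies, but the endpoint count in Lemma \ref{lemsquare} does not.

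\medskip
\noindent{\bf (P1):} Does $\mathcal F(Q)$ hold when $Q\subset\R$ is a self-similar fundamental domain?
\medskip

In higher dimensions there is a natural property between the frames of Theorem \ref{thframe} and the orthogonal bases which may fail to exist.

\medskip
\noindent{\bf (P2):} Does every convolution factor of the Lebesgue measure on a fundamental domain have a Riesz basis of exponentials?
\medskip

Finally, the counterexamples mentioned in the introduction all come from finite abelian groups. Theorem \ref{thclass} suggests that for unions of cubes there may be no other obstruction.

\medskip
\noindent{\bf (P3):} Let $Q\subset\R^d$ be a fundamental domain which is a finite union of lattice cubes. If $\mathcal F(Q)$ fails, does it fail for a pair in which one measure has finite support?

\begin{thebibliography}{99}

\bibitem{AFJ} L.-X. An, Y.-S. Fu and M.-X. Jiang, \emph{Characterization on spectra of self-similar measures and the dual spectral set conjecture}, arXiv:2609.05830.

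\bibitem{AH} L.-X. An and X.-G. He, \emph{A class of spectral Moran measures}, J. Funct. Anal. 266 (2014), 343--354.

\bibitem{Bo} M. Bownik, \emph{Selector form of Weaver's conjecture and frame sparsification}, arXiv:2405.18235.

\bibitem{CM} E. M. Coven and A. Meyerowitz, \emph{Tiling the integers with translates of one finite set}, J. Algebra 212 (1999), 161--174.

\bibitem{DC} Q.-R. Deng and J.-B. Chen, \emph{Uniformity of spectral self-affine measures}, Adv. Math. 380 (2021), 107568.

\bibitem{DL} D. E. Dutkay and C.-K. Lai, \emph{Uniformity of measures with Fourier frames}, Adv. Math. 252 (2014), 684--707.

\bibitem{FMM} B. Farkas, M. Matolcsi and P. M\'ora, \emph{On Fuglede's conjecture and the existence of universal spectra}, J. Fourier Anal. Appl. 12 (2006), 483--494.

\bibitem{FS} D. Freeman and D. Speegle, \emph{The discretization problem for continuous frames}, Adv. Math. 345 (2019), 784--813.

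\bibitem{Fu} B. Fuglede, \emph{Commuting self-adjoint partial differential operators and a group theoretic problem}, J. Funct. Anal. 16 (1974), 101--121.

\bibitem{GL} J.-P. Gabardo and C.-K. Lai, \emph{Spectral measures associated with the factorization of the Lebesgue measure on a set via convolution}, J. Fourier Anal. Appl. 20 (2014), 453--475; arXiv:1311.2209.

\bibitem{GGRT} J. Greb\'ik, R. Greenfeld, V. Rozho\v n and T. Tao, \emph{Measurable tilings by abelian group actions}, Int. Math. Res. Not. (2023).

\bibitem{JP} P. E. T. Jorgensen and S. Pedersen, \emph{Dense analytic subspaces in fractal $L^2$-spaces}, J. Anal. Math. 75 (1998), 185--228.

\bibitem{KLLL} M. N. Kolountzakis, C.-K. Lai, K. Lai and J. Li, \emph{Spectrality of factors of product spectral measures}, arXiv:2607.01500.

\bibitem{KM} M. N. Kolountzakis and M. Matolcsi, \emph{Tiles with no spectra}, Forum Math. 18 (2006), 519--528.

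\bibitem{La} I. \L aba, \emph{The spectral set conjecture and multiplicative properties of roots of polynomials}, J. London Math. Soc. 65 (2002), 661--671.

\bibitem{LL1} I. \L aba and I. Londner, \emph{The Coven--Meyerowitz tiling conditions for 3 odd prime factors}, Invent. Math. 232 (2023), 365--470.

\bibitem{LL2} I. \L aba and I. Londner, \emph{Splitting for integer tilings}, Int. Math. Res. Not. (2025).

\bibitem{LW} J. C. Lagarias and Y. Wang, \emph{Tiling the line with translates of one tile}, Invent. Math. 124 (1996), 341--365.

\bibitem{Le} T. Lewis, \emph{The factorization of the rectangular distribution}, J. Appl. Probab. 4 (1967), 529--542.

\bibitem{PW} S. Pedersen and Y. Wang, \emph{Universal spectra, universal tiling sets and the spectral set conjecture}, Math. Scand. 88 (2001), 246--256.

\bibitem{Ti} R. Tijdeman, \emph{Decomposition of the integers as a direct sum of two subsets}, in: Number Theory (Paris, 1992--1993), London Math. Soc. Lecture Note Ser. 215, Cambridge Univ. Press, 1995, 261--276.

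\bibitem{Zha} T. Zhang, \emph{Both directions of Fuglede's conjecture fail in dimension two}, arXiv:2607.15632.

\bibitem{Zho} T. Zhou, \emph{Spectrality of convolution and product measures: a block decomposition approach}, arXiv:2610.33987.

\end{thebibliography}

\end{document}
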